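\documentclass{amsart}

\usepackage[mathscr]{eucal}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amsmath}

\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem*{Thm*}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Not}[Thm]{Notation}

\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbL}{\mathbb{L}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cat}[1]{\mathscr{#1}}
\newcommand{\unit}{{1}}
\newcommand{\inv}{^{-1}}
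\newcommand{\ideal}[1]{\langle #1\rangle}
\newcommand{\potimes}[1]{^{\otimes #1}}
\newcommand{\DM}{\operatorname{DM}_{\mathrm{gm}}}
\newcommand{\Kb}{\operatorname{K}^{\mathrm{b}}}
\newcommand{\Db}{\operatorname{D}^{\mathrm{b}}}
\newcommand{\Spech}{\operatorname{Spec}^{\mathrm{h}}}
\newcommand{\ev}{\mathrm{even}}
\newcommand{\odd}{\mathrm{odd}}
\DeclareMathOperator{\Spc}{Spc}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Chow}{Chow}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\begin{document}

\title[The spectrum of Voevodsky motives]
{The spectrum of Voevodsky motives\\ is a universal spectral space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a perfect field and $p$ a prime invertible in~$k$. We embed the homogeneous spectrum of the polynomial ring $\Fp[v_0,v_1,\ldots]$ into the Balmer spectrum of Voevodsky's category of geometric motives over~$k$. The new prime ideals are obtained by letting the Milnor operations act on weight complexes, and we determine all inclusions among them. It follows that the motivic spectrum has infinite Krull dimension and is \emph{universal}: it contains every spectral space with a countable basis, even if $k$ is algebraically closed or finite. For countable~$k$ no other spectral space occurs, whereas every spectral space occurs for a suitable~$k$. On the new primes, the supports of Chow motives form a single chain, as do the supports of finite complexes in chromatic homotopy theory.
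\end{abstract}

\maketitle

\section*{Introduction}

Balmer~\cite{bal} attached to every essentially small tensor triangulated category~$\cat K$ a space $\Spc(\cat K)$, whose points are the prime thick $\otimes$-ideals and which classifies the radical ones. He identified this space for perfect complexes and for modular representations, and he observed that no classification was yet available in the younger subjects, among them the theory of motives. The motivic question was posed again in~\cite{icm}. For Voevodsky's category $\DM(k)$ of geometric motives~\cite{voe} it remains one of the main open problems of tensor triangular geometry.

With rational coefficients, the standard conjectures on mixed motives predict a single point. With integral or finite coefficients, work has proceeded along two lines. The first is to compute the spectra of subcategories. Gallauer~\cite{gal} did so for Tate motives over an algebraically closed field, where he found two primes modulo~$p$. Artin and Artin--Tate motives are studied by Balmer and Gallauer~\cite{bg1,bg2} and by Schemeil and Sparks~\cite{ss}, and real quadrics by Schemeil~\cite{sch}. By a theorem of Sanders~\cite{san}, such spectra are quotients of $\Spc(\DM(k))$ with connected fibres. These computations give no information on the size of the fibres.

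The second line is to construct primes of the whole category. Besides the kernels of the classical realizations, the main supply consists of the \emph{isotropic} primes of Vishik~\cite{vis-iso,vis-sym}. They are very numerous over some fields, but there are no inclusions among them. Over an algebraically closed field they reduce to a single prime for each~$p$, given by numerical equivalence. For $k=\bbC$ and coefficients in~$\Fp$, the \'etale prime and the numerical prime are the only two that we have seen written down. One might thus hope that the spectrum is small, at least over such fields, in keeping with the usual analogy between $\DM(k)$ and the derived category of~$\bbZ$.

\smallbreak

We show that the opposite is true. Let $k$ be a perfect field of exponential characteristic~$c$, let $p\neq c$ be a prime and let
$$
\cat K=\DM(k;R)\,,\qquad\text{where $R$ is one of }\ \bbZ[1/c]\,,\ \ \bbZ_{(p)}\,,\ \ \Fp\,.
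$$
The construction of our primes is short. A motive $M$ has a weight complex, which is a bounded complex of Chow motives. Take the mod~$p$ \'etale cohomology of each term over~$\bar k$. Among the Steenrod operations, the Milnor operations $Q_0,Q_1,\ldots$ have the virtue of commuting with algebraic correspondences. So, for any sequence $v=(v_0,v_1,\ldots)$ in a field of characteristic~$p$, we may add
$$
Q_v=v_0Q_0+v_1Q_1+v_2Q_2+\cdots
$$
to the differential and take homology. The result $F_v(M)$ is a homological tensor functor of~$M$, and its kernel is a prime. The real task is to decide how these primes are related. Give $\Fp[v]=\Fp[v_0,v_1,\ldots]$ the bigrading in which $v_i$ has degree $(1,p^i)$, and let $\Spech(\Fp[v])$ be its space of homogeneous prime ideals. Theorem~\ref{main-thm} gives the complete answer:

\begin{Thm*}[\textbf{Embedding theorem}]
The assignment $v\mapsto\ker F_v$ defines a spectral embedding
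$$
\varphi:\ \Spech\big(\Fp[v_0,v_1,\ldots]\big)\ \hookrightarrow\ \Spc(\cat K)\,.
$$
More precisely, for every homogeneous polynomial $f$ there is a motive $M\in\cat K$ such that $F_v(M)\neq0$ if and only if $f(v)=0$.
\end{Thm*}

Spectra of tensor triangulated categories are spectral spaces, and that of~$\cat K$ has a basis of cardinality at most $\max(|k|,\aleph_0)$ because $\cat K$ has no more objects than that. In Section~\ref{univ-sect} we show that for countable fields, and for many others, this count is the only restriction on its subspaces. Theorems~\ref{univ-thm} and~\ref{galois-thm} give:

\begin{Thm*}[\textbf{Universality}]
\ 
\begin{enumerate}
\item[(a)] Every spectral space with a countable basis admits a spectral embedding into $\Spc(\cat K)$. If $k$ is countable, no other spectral space does.
\smallbreak
\item[(b)] Every spectral space admits a spectral embedding into $\Spc(\DM(k;R))$ for some field $k$ of characteristic zero.
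\end{enumerate}
\end{Thm*}

In particular the motivic spectrum has infinite Krull dimension over every field, which to our knowledge was not known over any. Over~$\bbC$, over~$\bar\bbQ$ or over a finite field, it contains the underlying space of every scheme of finite type over~$\bbZ$, and the spectrum of every countable tensor triangulated category, such as that of finite spectra. A classification of the thick $\otimes$-ideals of motives would therefore include the classification of radical ideals in all those categories (Corollary~\ref{conseq-cor}). The computations quoted above could not detect this: the whole image of~$\varphi$ lies over one point of each of the spectra they describe (Corollary~\ref{fibre-cor}).

Mixed motives are essential here. Pure motives distinguish the new primes only by the first index $i$ with $v_i\neq0$, and this yields an analogue of the notion of type in the theorem of Hopkins and Smith~\cite{hs}. Here is Theorem~\ref{type-thm}:

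\begin{Thm*}[\textbf{Types of Chow motives}]
Let $R=\bbZ_{(p)}$ or $\Fp$. For every Chow motive $M$ with non-zero mod~$p$ cohomology, there is an integer $n\geq0$ such that $\varphi\inv(\supp M)=V(v_0,\ldots,v_{n-1})$. Every $n$ occurs.
\end{Thm*}

The proof of the embedding theorem has two parts. Section~\ref{schur-sect} shows that any locus where the \emph{dimension} of $F_v(M)$ jumps is the support of another motive. One then needs motives whose dimension jumps along a prescribed hypersurface. The difficulty is that projective varieties with interesting Milnor operations come with a large middle cohomology, on which the operations are hard to control. In Section~\ref{family-sect} we build varieties fibred over an elliptic curve whose fibres have cohomology in even degrees only. In Section~\ref{main-sect} we use two fibres to cancel all the unwanted operations.

Several ingredients are borrowed. Weight complexes are due to Gillet--Soul\'e~\cite{gs} and Bondarko~\cite{bon1}, and they were used to produce tensor functors on motives by Bachmann~\cite{bac} and Vishik~\cite{vis-iso}. The vanishing of Milnor operations on algebraic cycles goes back to Atiyah and Hirzebruch~\cite{ah}, and Vishik~\cite{vis-tor} applied these operations to torsion Chow motives. The idempotents of Section~\ref{schur-sect} are those of Jeff Smith, see~\cite[App.\,C]{rav}; we use them as Kuhn and Lloyd~\cite{kl} do in equivariant homotopy theory. Section~\ref{family-sect} relies on the projective approximations of classifying spaces of Serre and Ekedahl~\cite{eke}, and on a variant of the Atiyah--Hirzebruch class with one factor taken from an elliptic curve; compare Benoist and Ottem~\cite{bo}.

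We do not determine all the points of $\Spc(\cat K)$, and our method says nothing about rational coefficients. See Remark~\ref{final-rem}.

\tableofcontents

\section{Terminology and notation}
\label{basis-sect}

\begin{Not}
\label{spc-not}
We follow~\cite{bal} for primes and for the supports $\supp(a)=\{\cat P\mid a\notin\cat P\}$, and we write $\ideal a$ for the thick $\otimes$-ideal generated by~$a$. The supports of objects are exactly the closed subsets with quasi-compact complement \cite[Prop.\,2.14]{bal}. A map of spectral spaces is \emph{spectral} if the preimage of every quasi-compact open is a quasi-compact open. It is a \emph{spectral embedding} if moreover it is a homeomorphism onto its image. A \emph{Thomason subset} is a union of closed subsets with quasi-compact complements.
\end{Not}

\begin{Not}
\label{motives-not}
We keep $k$, $p$, $R$ and $\cat K=\DM(k;R)$ as in the introduction. For a smooth variety~$X$, let $h(X)$ be the dual of its motive, so that $h$ is contravariant. Let $\bbL=\unit(-1)[-2]$, so that $\Hom(\bbL^j,h(X))=\CH^j(X)\otimes R$. The summands of finite sums of objects $h(X)\otimes\bbL^j$, with $X$ smooth projective and $j\in\bbZ$, form the category $\Chow(k;R)\subset\cat K$ of Chow motives. There is an exact symmetric monoidal functor
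$$
t:\ \DM(k;R)\longrightarrow\Kb\big(\Chow(k;R)\big)\,,
$$
the \emph{weight complex}, which places a Chow motive in degree zero. See~\cite{bon1,bon2} for its existence and~\cite{aok} for the monoidal structure.
\end{Not}

\begin{Not}
\label{steenrod-not}
For a variety $X$ over $\bar k$ we write $H^*(X)=H^*_{\text{\'et}}(X,\Fp)$. We use the same notation for quotient stacks, that is, for equivariant cohomology. Tate twists are trivialized by a choice of roots of unity in~$\bar k$. Over~$\bbC$ one may read singular cohomology throughout.

The ring $H^*(X)$ is an unstable algebra over the Steenrod algebra. Let $Q_i$ ($i\geq0$) be the Milnor operations. For a finite sequence $I=(i_1,i_2,\ldots)$, let $P^I$ be the corresponding element of the Milnor basis; for $p=2$ this means $\mathrm{Sq}(2i_1,2i_2,\ldots)$. We put $P^I=0$ if $I$ has a negative entry. Let $\Delta_j$ be the sequence whose only non-zero entry is a $1$ in position~$j$, so that $P^{\Delta_j}$ has degree $2p^j-2$. We need the following facts.
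\begin{enumerate}
\item[(S\,1)] The $Q_i$ are derivations of degree $2p^i-1$ which anticommute and have square zero. The operation $Q_0$ is the Bockstein, and $Q_ix=(Q_0x)^{p^i}$ if $x$ has degree one. See~\cite{mil}.
\smallbreak
\item[(S\,2)] $P^IQ_h-Q_hP^I=\sum_{j\geq1}Q_{h+j}\,P^{I-p^h\Delta_j}$. See~\cite[Thm.\,4a]{mil}; for $p=2$ this is a case of Milnor's product formula.
\smallbreak
\item[(S\,3)] If $u$ has degree $2(i_1+i_2+\cdots)>0$, then $P^Iu$ is a $p$-th power. Indeed, $P^I$ has excess $2(i_1+i_2+\cdots)$ by~\cite{kra}.
\smallbreak
\item[(S\,4)] On a smooth projective variety, the $Q_i$ vanish on the classes of algebraic cycles. See~\cite{ah} over~$\bbC$ and~\cite{py} for \'etale cohomology.
\end{enumerate}
Let $\Lambda$ be the exterior Hopf algebra on the primitive elements $Q_0,Q_1,\ldots$\,. Tensor products of graded or $\bbZ/2$-graded objects obey the Koszul sign rule.
\end{Not}

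\begin{Not}
\label{point-not}
A \emph{point} is a sequence $v=(v_0,v_1,\ldots)$ in some field $L\supset\Fp$. A prime ideal of $\Fp[v]$ defines a point with values in its residue field. The word \emph{homogeneous} always refers to the bigrading $\deg v_i=(1,p^i)$. The subspace $\Spech(\Fp[v])$ of $\Spec(\Fp[v])$ is a spectral space, in which the sets $V(f)$ with $f$ homogeneous form a basis of closed subsets and have quasi-compact complements.
\end{Not}

\section{Milnor operations and prime ideals}
\label{prime-sect}

\begin{Lem}
\label{linear-lem}
The assignment $h(X)\mapsto H^*(X)$ extends to an additive symmetric monoidal functor $H$ from $\Chow(\bar k;R)$ to finite-dimensional graded $\Lambda$-modules.
\end{Lem}

\begin{proof}
As a functor to graded vector spaces, this is the usual \'etale realization. The K\"unneth isomorphism is $\Lambda$-linear by~(S\,1). It remains to see that a correspondence $\gamma$ from $X$ to~$Y$ acts $\Lambda$-linearly. Its action is composed of the pull-back to $X\times Y$, of the product with the class of~$\gamma$, and of $\int_X\otimes\,\mathrm{id}$. The first two are $\Lambda$-linear by naturality and~(S\,4). By~(S\,4) again, the class of the diagonal is annihilated by all~$Q_i$. Hence the Poincar\'e duality isomorphism $H^*(X)^\vee\to H^*(X)$ which it defines is $\Lambda$-linear. This isomorphism sends $\int_X$ to~$1$. Since $Q_i1=0$, we obtain
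\begin{equation}
\label{int-eq}
\textstyle\int_X\circ\,Q_i=0\qquad\text{for all }i\,,
\end{equation}
which says that $\int_X$ is $\Lambda$-linear.
\end{proof}

\begin{Def}
\label{F-def}
Let $v$ be a point with values in~$L$. On a finite-dimensional graded $\Lambda$-module almost all $Q_i$ vanish. After extension of scalars to~$L$, the sum $Q_v=\sum_iv_iQ_i$ is thus an odd operator of square zero. For $M\in\DM(\bar k;R)$, let $(C^\bullet,d)$ be the bounded complex of graded $\Lambda$-modules obtained by applying $H$ to~$t(M)$. We define
$$
F_v(M):=\text{the homology of }\Big(\ \bigoplus_jC^j\otimes L\ ,\ \ d+(-1)^jQ_v\ \Big)\,.
$$
It is $\bbZ/2$-graded by the parity of $j$ plus the cohomological degree. For $M\in\cat K$ we put $F_v(M)=F_v(M_{\bar k})$.
\end{Def}

\begin{Prop}
\label{F-prop}
The following hold.
\begin{enumerate}
\item[(a)] $F_v$ is a symmetric monoidal functor to finite-dimensional $\bbZ/2$-graded $L$-vector spaces, and it takes exact triangles to six-term exact sequences. In particular, $\ker F_v=\{M\in\cat K\mid F_v(M)=0\}$ is a prime of~$\cat K$.
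\smallbreak
\item[(b)] For fixed $M$, the number $\dim F_v(M)_{\ev}-\dim F_v(M)_{\odd}$ is independent of~$v$.
\smallbreak
\item[(c)] For fixed $M$ and~$r$, the condition $\dim F_v(M)\geq r$ is equivalent to the vanishing at~$v$ of finitely many polynomials with coefficients in~$\Fp$.
\end{enumerate}
\end{Prop}

\begin{proof}
The functor $F_v$ is composed of~$t$, of the termwise application of $(H\otimes L,Q_v)$, of totalization, and of homology over a field. The first three are exact and symmetric monoidal, and the last is homological and symmetric monoidal. This gives~(a). The number in~(b) can be computed before taking homology. For~(c), the dimension of $F_v(M)$ is $\sum_j\dim C^j$ minus twice the rank of the differential, which is a matrix of polynomials in~$v$. So we may take suitable minors.
\end{proof}

\begin{Def}
\label{phi-def}
Let $\varphi:\Spech(\Fp[v])\to\Spc(\cat K)$ send a homogeneous prime ideal, with associated point~$v$, to $\ker F_v$. We have
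\begin{equation}
\label{phi-eq}
\varphi\inv(\supp M)=\{\,v\mid F_v(M)\neq0\,\}\,.
\end{equation}
By Proposition~\ref{F-prop}\,(c), this subset is defined by finitely many polynomials, hence by their homogeneous components. So $\varphi$ is a spectral map.
\end{Def}

\section{From dimensions to supports}
\label{schur-sect}

\begin{Prop}
\label{jump-prop}
Let $M\in\DM(\bar k;R)$ and let $r$ be an integer. There exists $M'\in\cat K$ such that, for all points~$v$,
$$
F_v(M')\neq0\quad\Longleftrightarrow\quad\dim F_v(M)\geq r\,.
$$
If $M$ is a Chow motive and $R$ is $\bbZ_{(p)}$ or~$\Fp$, then $M'$ can be chosen to be a Chow motive.
\end{Prop}

The tool is the following form of Jeff Smith's construction.

\begin{Lem}
\label{young-lem}
For every $m\geq1$ there are an integer $N$ and an idempotent $e\in\bbZ_{(p)}[\Sigma_N]$ with the following property. If $W$ is a $\bbZ/2$-graded vector space over a field of characteristic~$p$, of even dimension~$a$ and odd dimension~$b$, then
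$$
e\cdot W\potimes N\neq0\quad\Longleftrightarrow\quad(p-1)a+b\geq(p-1)m\,.
$$
\end{Lem}

\begin{proof}
Let $\lambda$ be the partition with rows $\lambda_i=(p-1)(m+1-i)$ for $1\leq i\leq m$, and let $N=|\lambda|$. Write a column index as $j=(p-1)q+s$ with $1\leq s\leq p-1$. Column~$j$ has length $m-q$, so the hook length at $(i,j)$ is
$$
(\lambda_i-j)+(m-q-i)+1=p\,(m+1-i-q)-s\,.
$$
This is prime to~$p$. The Young symmetrizer of~$\lambda$, divided by the product of the hook lengths, is therefore an idempotent~$e$ of $\bbZ_{(p)}[\Sigma_N]$.

Let $W_0$ be the free $\bbZ/2$-graded $\bbZ_{(p)}$-module of ranks $a$ and~$b$. Then $e\cdot W_0\potimes N$ is free, and its formation commutes with base change. So the dimension of $e\cdot W\potimes N$ is the same as in characteristic zero. There, the hook theorem~\cite{br}, \cite[Cor.\,1.9]{del} says that it is non-zero if and only if $\lambda_{a+1}\leq b$. This is the stated condition.
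\end{proof}

\begin{proof}[Proof of Proposition~\ref{jump-prop}]
Let $a(v)$ and $b(v)$ be the even and odd dimensions of $F_v(M)$. Their difference $\chi=a(v)-b(v)$ is constant. So the condition $\dim F_v(M)\geq r$ has the form $a(v)\geq a_0$ for some integer~$a_0$. Choose an integer $m$ with
$$
p\,(a_0-1)-\chi\ <\ (p-1)\,m\ \leq\ p\,a_0-\chi\,.
$$
Since $(p-1)a(v)+b(v)=p\,a(v)-\chi$, our condition is equivalent to $(p-1)a(v)+b(v)\geq(p-1)m$. If $m\leq0$, we take $M'=\unit$. Otherwise let $N$ and $e$ be as in Lemma~\ref{young-lem}. If $R$ is $\bbZ_{(p)}$ or~$\Fp$, let $M''=e\cdot M\potimes N$. If $R=\bbZ[1/c]$, choose an integer $g$ prime to~$p$ with $ge\in\bbZ[\Sigma_N]$, and let $M''$ be the cone of $g-ge$ acting on~$M\potimes N$. In both cases $F_v(M'')$ vanishes if and only if $e\cdot F_v(M)\potimes N$ does. So $M''$ has the required property over~$\bar k$.

The motive $M''$ is defined over a finite extension of~$k$. Let $M'$ be its push-forward to~$k$. Then $M'_{\bar k}$ is a finite sum of Galois conjugates of~$M''$. Conjugation induces isomorphisms on \'etale cohomology which respect the Milnor operations and the action of correspondences. So the conjugates of $M''$ all have isomorphic images under~$F_v$, and $M'$ is as required.
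\end{proof}

\section{A family over an elliptic curve}
\label{family-sect}

In this section we work over~$\bar k$. Given a class $u$ of degree four with $Q_0u=0$, we put
$$
u_0=u\qquad\text{and}\qquad u_i=P^{\Delta_i}u\quad(i\geq1)\,.
$$
The class $u_i$ has degree $2p^i+2$ for every $i\geq0$.

\begin{Lem}
\label{alt-lem}
We have $Q_iu_i=0$ and $Q_ju_i=-Q_iu_j$ for all $i,j\geq0$.
\end{Lem}

\begin{proof}
Applying (S\,2) with $h=0$ to the class~$u$ gives
$$
Q_0P^Iu+\sum_{j\geq1}Q_j\,P^{I-\Delta_j}u=0\,.
$$
For $I=\Delta_i$ this is $Q_0u_i+Q_iu_0=0$. For $I=\Delta_i+\Delta_j$ with $i,j\geq1$, the class $P^Iu$ is a $p$-th power by~(S\,3), so the first term vanishes. What remains is $Q_iu_j+Q_ju_i=0$ if $i\neq j$, and $Q_iu_i=0$ if $i=j$.
\end{proof}

Our goal is a projective variety on which there are no further relations of this kind for $i,j\leq n$, while everything of higher index disappears.

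\begin{Prop}
\label{family-prop}
For every $n\geq1$ there are a smooth projective morphism $X\to E$ onto an elliptic curve, a fibre $\iota:Z\hookrightarrow X$, and a class $u\in H^4(X)$ with $Q_0u=0$, such that:
\begin{enumerate}
\item[(a)] $H^*(Z)$ is concentrated in even degrees.
\smallbreak
\item[(b)] Each $\iota^*u_i$ is the class of an algebraic cycle, and $\iota^*u_i=0$ for $i>n$.
\smallbreak
\item[(c)] $Q_ju_i\neq0$ for $0\leq i<j\leq n$.
\end{enumerate}
\end{Prop}

We first construct the class on a stack, and then approximate the stack.

\begin{Not}
\label{group-not}
Let $C_p$ be a cyclic group of order~$p$ with generator~$\sigma$, and let $\pi=\sigma-1$. Consider the $C_p$-lattice $\fa=\bbZ[\sigma]/(1+\sigma+\cdots+\sigma^{p-1})$ and its dual $\fa'=\Hom(\fa,\bbZ)$. Both are free of rank one over the ring of $p$-th cyclotomic integers, in which $\pi^{p-1}$ is a unit times~$p$. Let $T$ and $T'$ be the tori with cocharacter lattices $\fa$ and~$\fa'$, and let
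$$
\Gamma=(T\times T')\rtimes C_p\,.
$$
This group is linearly reductive. The fixed subgroups $T^\sigma\simeq\pi\inv\fa/\fa$ and $T'^{\,\sigma}\simeq\pi\inv\fa'/\fa'$ are cyclic of order~$p$.

Let $\tilde E$ be an elliptic curve on which $\sigma$ acts as the translation by a point of order~$p$, and let $E=\tilde E/C_p$. We let $\Gamma\times\Gm$ act on $\tilde E$ through~$C_p$ and put
$$
\cat X=[\,\tilde E/(\Gamma\times\Gm)\,]\,.
$$
The stack $\cat X$ is fibred over~$E$ with fibre $B(T\times T'\times\Gm)$.
\end{Not}

\begin{Lem}
\label{class-lem}
There is a class $u\in H^4(\cat X)$ such that $Q_0u=0$ and $Q_ju_i\neq0$ for all $i\neq j$.
\end{Lem}

\begin{proof}
The $C_p$-torsor $\tilde E\to E$ turns $\fa\otimes\bbZ_p$ and $\fa'\otimes\bbZ_p$ into local systems on~$\cat X$, which we again denote by $\fa$ and~$\fa'$. It likewise defines twisted forms of $T$ and~$T'$, and $\cat X$ carries a tautological torsor under each of these. The Kummer sequences give classes
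$$
z\in H^2(\cat X,\fa)\qquad\text{and}\qquad z'\in H^2(\cat X,\fa')\,.
$$
Let $u$ be the reduction modulo~$p$ of $z\cup z'\in H^4(\cat X,\bbZ_p)$. Then $Q_0u=0$.

The subgroup $T^\sigma\times T'^{\,\sigma}\times C_p$ of $\Gamma$ gives a morphism $E\times B(\bbZ/p)\times B(\bbZ/p)\to\cat X$, and we pull everything back along it. Let $x\in H^1(E)$ be the class of the covering~$\tilde E$. It is non-zero, and all Steenrod operations of positive degree annihilate it. Let $x_1,x_2$ be the generators of degree one on the two other factors, and let $y_1=Q_0x_1$ and $y_2=Q_0x_2$. We compute up to non-zero scalars.

The tautological torsors are now induced from $T^\sigma$ and~$T'^{\,\sigma}$. Therefore $z$ is the image of $x_1$ under the connecting map of
\begin{equation}
\label{lattice-eq}
0\longrightarrow\fa\longrightarrow\pi\inv\fa\longrightarrow\Fp\longrightarrow0\,,
\end{equation}
and similarly for $z'$ and~$x_2$. Evaluation maps the tensor product of~\eqref{lattice-eq} with~$\fa'$ to the sequence $0\to\bbZ_p\to p\inv\bbZ_p\to\Fp\to0$. On the right-hand terms it induces a non-zero $\sigma$-invariant map $\fa'/p\fa'\to\Fp$, which must be the projection onto $\fa'/\pi\fa'$. Since connecting maps are compatible with cup products, we get
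$$
u=Q_0(x_1\cup\bar z')\,,
$$
where $\bar z'$ is the reduction of $z'$ modulo~$\pi$.

Now $\bar z'$ is the image of $x_2$ under the connecting map of the extension $\pi\inv\fa'/\pi\fa'$ of $\Fp$ by~$\Fp$. For $p$ odd, this extension is the $\Fp$-local system of rank two with unipotent monodromy and class~$x$, so that $\bar z'=xx_2$. For $p=2$ it is $\bbZ/4$ twisted by the sign, so that $\bar z'=xx_2+y_2$. Writing $w=xx_1x_2$, we find
$$
u=Q_0w\quad\text{for $p$ odd}\,,\qquad\qquad u=Q_0w+y_1y_2\quad\text{for }p=2\,.
$$
The subring $\Fp[y_1,y_2]$ is stable under all Steenrod operations and is annihilated by all~$Q_j$, so the extra term plays no role. By~(S\,2), we have $P^{\Delta_i}Q_0w=Q_iw+Q_0P^{\Delta_i}w$ for $i\geq1$. Here $P^{\Delta_i}w$ is zero for $p$ odd, and it is $x\,(x_1x_2)^{2^i}$ for $p=2$. In both cases $Q_0$ annihilates it. Hence, for all $i,j\geq0$,
$$
Q_ju_i=Q_jQ_iw=x\cdot\big(y_1^{p^i}y_2^{p^j}-y_1^{p^j}y_2^{p^i}\big)\,.
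$$
This is non-zero for $i\neq j$.
\end{proof}

\begin{Lem}
\label{approx-lem}
Let $d\geq2$ be even. There is a variety $\tilde Z$ with a free action of $\Gamma\times\Gm$ which is a torsor under $T\times T'\times\Gm$ over a smooth projective variety~$Z$ of dimension~$d$, such that the map
$$
H^q\big(B(T\times T'\times\Gm)\big)\longrightarrow H^q(Z)
$$
is bijective for $q<d$ and zero for $q>d$. The cohomology of $Z$ is concentrated in even degrees.
\end{Lem}

\begin{proof}
Embed $\Gamma$ in some $\mathrm{SL}_r$ and let $s=d+2$. Let $W$ be the space of tuples $(g_1,\ldots,g_s,a_1,\ldots,a_s)$, where the $g_i$ are $r\times r$ matrices and the $a_j$ are scalars. Let $\Gamma$ act by left multiplication on the~$g_i$, and let $\Gm$ act by homotheties. Let $\Omega\subset W$ be the open subset where some $\det g_i$ and some $a_j$ are non-zero. Its complement has codimension~$s$. On each chart $\{a_j\det g_i\neq0\}$, the group $\Gamma\times\Gm$ acts freely, and the quotient is the product of $\Gamma\backslash\mathrm{GL}_r$ with an affine space. So we have smooth quotients
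$$
U=\Omega/(T\times T'\times\Gm)\qquad\text{and}\qquad U'=\Omega/(\Gamma\times\Gm)\,,
$$
and $U\to U'$ is an \'etale $C_p$-covering. They are open in the projective varieties
$$
\bar U=\Proj\bar k[W]^{T\times T'}\qquad\text{and}\qquad\bar U'=\Proj\bar k[W]^{\Gamma}\,,
$$
and $U$ is the preimage of $U'$ under the finite map $\bar U\to\bar U'$. The $\det g_i$ form a regular sequence in~$\bar k[W]$, hence in $\bar k[W]^\Gamma$ because $\Gamma$ is linearly reductive. So do the~$a_j$. Thus $\bar U'\smallsetminus U'$ has codimension at least~$s$.

Embed $\bar U'$ in a projective space. By Bertini's theorem, a general linear section $Z_1'$ of dimension $d+1$ is contained in~$U'$ and is smooth. Let $Z'\subset Z_1'$ be a smooth section by a hypersurface of degree~$p$. Let $Z\subset Z_1\subset U$ be the preimages of $Z'\subset Z_1'$, and let $\tilde Z\subset\Omega$ be the preimage of~$Z$.

We compare $Z$ with $U$ by a weak Lefschetz argument. Let $N=\dim U$, let $j:U\to\bar U$ be the inclusion, and let $\cat F=Rj_*\Fp[N]$. This complex lies in non-negative perverse degrees. By Artin's vanishing theorem~\cite[\S\,4.1]{bbd}, its compactly supported cohomology on any affine open vanishes in negative degrees. Since $\bar U\smallsetminus Z$ is a union of $N-d$ affine opens, the Mayer--Vietoris sequence gives $H^i_c(\bar U\smallsetminus Z,\cat F)=0$ for $i\leq d-N$. As $Z$ is contained in~$U$, it follows that $H^q(U)\to H^q(Z)$ is bijective for $q<d$. On the other hand, $H^q(U)=H^q(B(T\times T'\times\Gm))$ for $q<2s-1$. This proves the claim for $q<d$.

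The cohomology of $B(T\times T'\times\Gm)$ is a polynomial ring on first Chern classes of line bundles. By Poincar\'e duality, and because $d$ is even, $Z$ has no cohomology of odd degree. Finally, these line bundles are defined on the projective variety~$Z_1$, in which the class of the divisor $Z$ is divisible by~$p$. So every intersection number of $d$ of them on~$Z$ is divisible by~$p$. A polynomial in their Chern classes of cohomological degree $q>d$ thus pairs to zero with all of $H^{2d-q}(Z)$, and hence vanishes.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{family-prop}]
Apply Lemma~\ref{approx-lem} with $d=4p^n$ and put
$$
X=(Z\times\tilde E)/C_p=(\tilde Z\times\tilde E)/(\Gamma\times\Gm)\,.
$$
This is smooth and projective over~$E$ with fibre~$Z$, so (a) holds. The second projection gives a morphism $X\to\cat X$ over~$E$, and we let $u$ be the pull-back of the class of Lemma~\ref{class-lem}.

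The classes $\iota^*u_i$ come from $B(T\times T'\times\Gm)$, so they are algebraic. For $i>n$ their degree is $2p^i+2>4p^n=d$, so they vanish. This is~(b).

Both $X$ and $\cat X$ become products after pull-back to~$\tilde E$, and their fibres have even cohomology. By the Leray spectral sequence, their cohomology in an odd degree~$q$ is $H^1$ of~$E$ with coefficients in the local system formed by $H^{q-1}$ of the fibres. So $H^q(\cat X)\to H^q(X)$ is bijective for odd $q<d$. For $i<j\leq n$, the class $Q_ju_i$ has degree $2p^i+2p^j+1<4p^n$. Hence (c) follows from Lemma~\ref{class-lem}.
\end{proof}

\section{The embedding theorem}
\label{main-sect}

\begin{Thm}
\label{main-thm}
For every homogeneous $f\in\Fp[v]$ there is a motive $M\in\cat K$ such that, for all points~$v$, we have $F_v(M)\neq0$ if and only if $f(v)=0$. Consequently, the map
$$
\varphi:\ \Spech(\Fp[v])\longrightarrow\Spc(\cat K)
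$$
of Definition~\ref{phi-def} is a spectral embedding. In particular, $\varphi(\fp)\subset\varphi(\fp')$ if and only if $\fp\supset\fp'$.
\end{Thm}

The key step is to realize the tautological line on $\bbP^n$ by a morphism of motives whose source has constant dimension.

\begin{Not}
\label{A-not}
Fix $n\geq1$ and let $A=\bigoplus_{i=0}^n\bbL^{p^i+1}$. For a point $v$ with values in~$L$, the space $F_v(A)$ is $L^{n+1}$, in even degree. We write $\bar v=(v_0,\ldots,v_n)\in F_v(A)$.
\end{Not}

\begin{Lem}
\label{line-lem}
There are a morphism $\rho:N\to A$ in $\DM(\bar k;R)$ and an integer $r\geq1$ such that, for all points~$v$:
\begin{enumerate}
\item[(a)] If $\bar v\neq0$, then $\dim F_v(N)=r$ and the image of $F_v(\rho)$ is the line spanned by~$\bar v$.
\smallbreak
\item[(b)] If $\bar v=0$, then $\dim F_v(N)=r+2n$.
\end{enumerate}
\end{Lem}

\begin{proof}
Take $X$, $Z$ and $u$ from Proposition~\ref{family-prop}. Let $Z_\infty$ be a second fibre and let $X^\circ=X\smallsetminus Z_\infty$. Cycles representing $\iota^*u_0,\ldots,\iota^*u_n$ define a morphism $\alpha:A\to h(Z)$. Define $N$ by an exact triangle
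$$
N\longrightarrow h(X^\circ)\oplus A\xrightarrow{\ (\iota^*,\,-\alpha)\ }h(Z)\longrightarrow N[1]\,,
$$
and let $\rho$ be the projection to~$A$. By the Gysin triangle, $h(X^\circ)$ is the cone of the Gysin morphism $\gamma:h(Z_\infty)\otimes\bbL\to h(X)$. So $t(N)$ is the complex
$$
h(Z_\infty)\otimes\bbL\xrightarrow{\ (\gamma,\,0)\ }h(X)\oplus A\xrightarrow{\ (\iota^*,\,-\alpha)\ }h(Z)
$$
in degrees $-1,0,1$, and $t(\rho)$ is the evident projection.

Let $I\subset H^{\ev}(X)$ be the image of~$\gamma$. We claim that
\begin{equation}
\label{I-eq}
I=\{\,b\in H^{\ev}(X)\mid\iota^*b=0\,\}\,,\qquad Q_j(I)=0\,,\qquad Q_j\big(H^{\odd}(X)\big)\subset I\,.
\end{equation}
Indeed, $I$ is the kernel of the restriction to~$X^\circ$. The variety $X^\circ$ is smooth and proper over an affine curve, and its fibres have even cohomology. So $H^{\ev}(X^\circ)$ is the space of sections of the local system formed by the cohomology of the fibres, and it injects into~$H^*(Z)$. This proves the first assertion. The $Q_j$ have odd degree, so they vanish on $H^*(Z_\infty)$, and they commute with~$\gamma$ by Lemma~\ref{linear-lem}. This proves the second. The third follows from the first, since classes of odd degree restrict to zero on~$Z$.

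We now extend scalars to~$L$ and compute the even part of $F_v(N)$. The total complex of Definition~\ref{F-def} has
$$
\text{even part }\ H^{\ev}(X)\oplus L^{n+1}\,,\qquad
\text{odd part }\ H^*(Z_\infty)\oplus H^{\odd}(X)\oplus H^*(Z)\,.
$$
The even boundaries are the elements $(\gamma(a)+Q_vb,\,0)$ with $b$ odd. By~\eqref{I-eq} they form the subspace $I\oplus0$, whatever $v$ is. An even element $(b,\xi)$ is a cycle if and only if
$$
\iota^*b=\sum_{i=0}^n\xi_i\,\iota^*u_i\qquad\text{and}\qquad Q_vb=0\,.
$$
By~\eqref{I-eq}, the first condition says that $b\in\sum_i\xi_iu_i+I$, and the second then says that $Q_v(\sum_i\xi_iu_i)=0$. Hence $F_v(\rho)$ induces an isomorphism
$$
F_v(N)_{\ev}\ \simeq\ \Big\{\,\xi\in L^{n+1}\ \Big|\ Q_v\Big(\sum_{i=0}^n\xi_iu_i\Big)=0\,\Big\}\,.
$$

For $j>n$ we have $u_j\in I$ by Proposition~\ref{family-prop}\,(b), so that $Q_ju_i=-Q_iu_j=0$ by Lemma~\ref{alt-lem}. The same lemma now gives
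$$
Q_v\Big(\sum_{i=0}^n\xi_iu_i\Big)=\sum_{0\leq i<j\leq n}(\xi_iv_j-\xi_jv_i)\,Q_ju_i\,.
$$
The classes $Q_ju_i$ in this sum are non-zero by Proposition~\ref{family-prop}\,(c). Their degrees $2p^i+2p^j+1$ are pairwise distinct, so they are linearly independent. It follows that $F_v(N)_{\ev}$ is the line $L\bar v$ if $\bar v\neq0$, and all of $L^{n+1}$ if $\bar v=0$. By Proposition~\ref{F-prop}\,(b), the odd dimension differs from the even one by a constant. Both statements follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main-thm}]
If $f$ is constant, take $M=0$ or $M=\unit$. Otherwise choose $n\geq1$ with $f\in\Fp[v_0,\ldots,v_n]$, and let $(m,q)$ be the degree of~$f$, where $m\geq1$. Write
$$
f=\sum c_{i_1\ldots i_m}\,v_{i_1}\cdots v_{i_m}\,,\qquad c_{i_1\ldots i_m}\in\bbZ\,,
$$
where the sum is over sequences with $p^{i_1}+\cdots+p^{i_m}=q$. The summand of $A\potimes m$ indexed by such a sequence is~$\bbL^{q+m}$. So the coefficients of~$f$ define a morphism $\tilde f:A\potimes m\to\bbL^{q+m}$, and $F_v(\tilde f)$ sends $\bar v\potimes m$ to~$f(v)$. Let $M_f$ be the cone of
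$$
N\potimes m\xrightarrow{\ \rho\potimes m\ }A\potimes m\xrightarrow{\ \tilde f\ }\bbL^{q+m}\,.
$$
If $\bar v\neq0$, then by Lemma~\ref{line-lem} the functor $F_v$ turns this composite into a linear form on a space of dimension~$r^m$, which is non-zero exactly when $f(v)\neq0$. Therefore
$$
\dim F_v(M_f)=\begin{cases}r^m-1&\text{if }f(v)\neq0\,,\\ r^m+1&\text{if }f(v)=0\text{ and }\bar v\neq0\,.\end{cases}
$$
If $\bar v=0$, then $f(v)=0$ and $\dim F_v(M_f)\geq(r+2n)^m-1\geq r^m+1$. Thus $f(v)=0$ if and only if $\dim F_v(M_f)\geq r^m+1$, and Proposition~\ref{jump-prop} provides the motive~$M$.

We know that $\varphi$ is spectral. By~\eqref{phi-eq} and what we have just proved, every basic closed subset $V(f)$ is the preimage of a closed subset of $\Spc(\cat K)$. As the source is a $T_0$-space, $\varphi$ is injective and is a homeomorphism onto its image. The last assertion follows because the closure of a prime of~$\cat K$ consists of the primes contained in it~\cite[Prop.\,2.9]{bal}.
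\end{proof}

\section{Universality}
\label{univ-sect}

\begin{Def}
\label{cube-def}
For an infinite set~$J$, let $\bbS^J$ be the set of subsets of~$J$, with the coarsest topology in which the sets $Y_\alpha=\{S\subset J\mid\alpha\in S\}$ are closed for all $\alpha\in J$. This is a product of Sierpi\'nski spaces, and it is spectral. Its closed subsets with quasi-compact complement are the subsets which are stable under enlarging~$S$ and which depend only on the intersection of~$S$ with some finite subset of~$J$.
\end{Def}

\begin{Lem}
\label{cube-lem}
Let $\psi:\bbS^J\to\Spc(\cat K)$ be a spectral map, and suppose that there are objects $M_\alpha\in\cat K$ with $\psi\inv(\supp M_\alpha)=Y_\alpha$ for all $\alpha\in J$. Then $\psi$ has a spectral retraction, and every spectral space with a basis of cardinality at most~$|J|$ admits a spectral embedding into the image of~$\psi$.
\end{Lem}

\begin{proof}
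The retraction is $\cat P\mapsto\{\alpha\mid M_\alpha\notin\cat P\}$. Let $Y$ be a spectral space with a basis of cardinality at most~$|J|$. Its quasi-compact opens are finite unions of basic opens, so they can be listed as $(U_\alpha)_{\alpha\in J}$, possibly with repetitions. The map $Y\to\bbS^J$ given by $y\mapsto\{\alpha\mid y\notin U_\alpha\}$ pulls the complement of $Y_\alpha$ back to~$U_\alpha$. Hence it is a spectral embedding.
\end{proof}

\begin{Thm}
\label{univ-thm}
The space $\bbS^\bbN$ is a retract of $\Spc(\cat K)$, and every spectral space with a countable basis admits a spectral embedding into $\Spc(\cat K)$. If $k$ is countable, no other spectral space does.
\end{Thm}

\begin{proof}
For $S\subset\bbN$, the ideal $\fp_S=(v_i\mid i\in S)$ of $\Fp[v]$ is homogeneous and prime. It contains a polynomial if and only if every monomial of that polynomial involves some $v_i$ with $i\in S$. So $S\mapsto\fp_S$ is spectral, and so is $\psi(S)=\varphi(\fp_S)$. Theorem~\ref{main-thm} for $f=v_i$ gives a motive $M_i$ with $\psi\inv(\supp M_i)=Y_i$, and Lemma~\ref{cube-lem} applies.

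If $k$ is countable, the category of finite correspondences between smooth $k$-varieties is equivalent to a countable category. This property is preserved by the successive steps in the construction of~$\cat K$. So there are only countably many supports, and every subspace of $\Spc(\cat K)$ has a countable basis.
\end{proof}

Recall from~\cite{bhs} that a spectral space is \emph{weakly noetherian} if each of its points is the intersection of a Thomason subset with the complement of a Thomason subset. This is the standing hypothesis of the theory of stratification developed there.

\begin{Cor}
\label{conseq-cor}
The following hold.
\begin{enumerate}
\item[(a)] The category $\cat K$ has a chain of primes which is order-isomorphic to the real line. In particular, $\Spc(\cat K)$ has infinite Krull dimension.
\smallbreak
\item[(b)] The space $\Spc(\cat K)$ is not weakly noetherian.
\smallbreak
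\item[(c)] Let $\cat L$ be any tensor triangulated category with countably many isomorphism classes of objects. Then $\Spc(\cat L)$ embeds into $\Spc(\cat K)$. Moreover, there is a surjection from the lattice of thick $\otimes$-ideals of~$\cat K$ onto the lattice of radical thick $\otimes$-ideals of~$\cat L$ which preserves arbitrary joins and finite meets.
\end{enumerate}
\end{Cor}

\begin{proof}
For~(a), identify $\bbN$ with~$\bbQ$ and apply $\psi$ to the Dedekind cuts.

For~(b), let $S\subset\bbN$ be infinite. Suppose that $\psi(S)$ lies in a Thomason subset~$Y$ and not in a Thomason subset~$Y'$. Choose a motive $M$ with $\psi(S)\in\supp M\subset Y$. The set $\psi\inv(\supp M)$ depends on finitely many indices, so $\psi(S\smallsetminus\{i\})\in Y$ for all large $i\in S$. This is a proper generalization of~$\psi(S)$, so it does not lie in~$Y'$. Hence $Y\smallsetminus Y'$ has more than one point.

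For~(c), the space $\Spc(\cat L)$ is spectral with a countable basis, so Theorem~\ref{univ-thm} applies. Under a spectral embedding, every quasi-compact open of the source is the preimage of a quasi-compact open. So taking preimages is surjective on Thomason subsets. These correspond to the radical thick $\otimes$-ideals by~\cite[Thm.\,4.10]{bal}, and all thick $\otimes$-ideals of~$\cat K$ are radical because $\cat K$ is rigid.
\end{proof}

\begin{Cor}
\label{fibre-cor}
Let $d\geq0$. Let $\cat K_d\subset\cat K$ be the tensor triangulated subcategory generated by the Tate twists of the motives of those smooth projective varieties which have dimension at most~$d$, or whose geometric $p$-adic cohomology is torsion-free. Then a single fibre of $\Spc(\cat K)\to\Spc(\cat K_d)$ contains a copy of every spectral space with a countable basis. For $d=0$, this fibre contains the whole image of~$\varphi$.
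\end{Cor}

\begin{proof}
Let $n\geq0$ be the least integer with $p^n>d$. On varieties of dimension at most~$d$, the $Q_i$ with $i\geq n$ vanish for degree reasons. On varieties with torsion-free cohomology $Q_0$ vanishes, and so does $Q_i=P^{\Delta_i}Q_0-Q_0P^{\Delta_i}$. Hence every object of~$\cat K_d$ has a weight complex on which all $Q_i$ with $i\geq n$ act by zero. So $\varphi(\fp)\cap\cat K_d$ is the same for all $\fp\in V(v_0,\ldots,v_{n-1})$. Now repeat the proof of Theorem~\ref{univ-thm} with the variables $v_n,v_{n+1},\ldots$\,.
\end{proof}

\begin{Rem}
The category $\cat K_0$ contains the Artin--Tate motives and the motives of quadrics, curves and abelian varieties. Adding direct summands does not change its spectrum~\cite[Prop.\,3.13]{bal}.
\end{Rem}

There are only countably many Milnor operations. To obtain larger spaces we replace them by a Galois group, acting on numerical motives as studied in~\cite{vis-iso}. This needs no geometry, but it gives nothing for algebraically closed or finite fields.

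\begin{Thm}
\label{galois-thm}
Suppose that $k$ has a Galois extension $k'$ with group $G=\prod_{\alpha\in J}\bbZ/p$, where $J$ is infinite. Then $\bbS^J$ is a retract of $\Spc(\cat K)$, and every spectral space with a basis of cardinality at most~$|J|$ admits a spectral embedding into $\Spc(\cat K)$. This applies to $k=\bar\bbQ(x_\alpha\mid\alpha\in J)$ for every infinite set~$J$.
\end{Thm}

Let $\cat S$ be the idempotent completion of the quotient of $\Chow(k';\Fp)$ by numerical equivalence modulo~$p$. It is a semisimple abelian rigid tensor category with finite Hom sets and with $\End(\unit)=\Fp$. Indeed, Jannsen's argument~\cite{jan} applies: traces can be computed in mod~$p$ cohomology, so the radical of the finite algebra of homological endomorphisms of a motive is numerically trivial.

For a finite subgroup $G'\subset G$, let $\cat S^{G'}$ be the abelian tensor category of $G'$-equivariant objects of~$\cat S$. We have a tensor triangulated functor and an exact functor
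$$
i:\Db(\Fp G')\to\Db(\cat S^{G'})\qquad\text{and}\qquad g:\Db(\cat S^{G'})\to\Db(\Fp G')\,,
$$
given termwise by $i(W)=W\otimes\unit$ and $g(C)=\Hom_{\cat S}(\unit,C)$. Here $\Db(\Fp G')$ is formed with finite-dimensional modules.

\begin{Lem}
\label{equiv-lem}
The map $\Spc(i)$ is a homeomorphism. It identifies the support of an object $C$ with the support of $g(C\otimes C^\vee)$.
\end{Lem}

\begin{proof}
For any~$C$, the complex $ig(C)$ is the $\unit$-isotypic component of~$C$, hence a direct summand. So $ig(C\otimes C^\vee)\in\ideal C$. The coevaluation $\unit\to C\otimes C^\vee$ factors through this summand, and it becomes a split monomorphism after tensoring with~$C$. Hence $\ideal C=\ideal{ig(C\otimes C^\vee)}$. Moreover $g(i(W)\otimes C)\simeq W\otimes g(C)$ and $gi(W)\simeq W$. So $i(W')\in\ideal{i(W)}$ implies $W'\in\ideal W$. All thick $\otimes$-ideals of both categories are radical, by rigidity. Thus $\Spc(i)$ induces a bijection between the lattices of supports, that is, between the lattices of quasi-compact opens. A spectral map with this property is a homeomorphism.
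\end{proof}

\begin{proof}[Proof of Theorem~\ref{galois-thm}]
For a finite subset $B\subset J$, the group $G_B=(\bbZ/p)^B$ is both a subgroup and a quotient of~$G$. The space $\Spc(\Db(\Fp G_B))$ is the homogeneous spectrum of $H^*(G_B,\Fp)$, with the cohomological support; see~\cite{bcr} and~\cite[Prop.\,8.5]{sss}. Let $y_\alpha$ be the Bockstein of the $\alpha$-th coordinate character. For $S\subset J$, let $\fp_{S,B}$ be the radical of the ideal generated by the $y_\alpha$ with $\alpha\in S\cap B$. It is a homogeneous prime.

The weight complex and base change to~$k'$ give a tensor triangulated functor $\cat K\to\Db(\cat S^{G_B})$. Pulling back $\fp_{S,B}$ by means of Lemma~\ref{equiv-lem}, we obtain the prime
$$
\cat P_{S,B}=\{\,M\in\cat K\mid\fp_{S,B}\notin\supp(\cat E_M|_{G_B})\,\}\,,\qquad
\cat E_M:=\Hom_{\cat S}\big(\unit,\,t(M)_{k'}\otimes t(M)_{k'}^\vee\big)\,.
$$
Here $\cat E_M$ is a bounded complex of finite continuous $G$-modules, so it is inflated from $G_{B_0}$ for some finite~$B_0$. The support of an inflated complex is the preimage of its support. So, for $B\supset B_0$, the condition $M\in\cat P_{S,B}$ is independent of~$B$. Let $\psi(S)$ consist of those $M$ which lie in $\cat P_{S,B}$ for all large~$B$. It is a prime, since each axiom involves only finitely many objects.

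The condition $M\notin\psi(S)$ depends only on $S\cap B_0$ and is stable under enlarging~$S$. So $\psi:\bbS^J\to\Spc(\cat K)$ is spectral. Let $k_\alpha/k$ be the extension of degree~$p$ given by the $\alpha$-th coordinate, and let $M_\alpha=h(\Spec k_\alpha)$. For $\alpha\in B$, the image of $M_\alpha$ in $\Db(\cat S^{G_B})$ is the image under~$i$ of the permutation module on that coordinate, whose support is $V(y_\alpha)$. Hence $\psi\inv(\supp M_\alpha)=Y_\alpha$, and we conclude by Lemma~\ref{cube-lem}. For the last assertion, adjoin the $p$-th roots of the~$x_\alpha$.
\end{proof}

\section{Chow motives}
\label{chow-sect}

\begin{Def}
The \emph{height} of a point $v$ is the least $h$ with $v_h\neq0$. The point $v=0$ has infinite height.
\end{Def}

\begin{Thm}
\label{type-thm}
Let $R=\bbZ_{(p)}$ or~$\Fp$, and let $M\in\Chow(k;R)$ satisfy $H(M_{\bar k})\neq0$. There is a unique integer $n\geq0$, the \emph{type} of~$M$, such that $F_v(M)\neq0$ if and only if $v$ has height at least~$n$. Thus
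$$
\varphi\inv(\supp M)=V(v_0,\ldots,v_{n-1})\,.
$$
Chow motives of every type exist over~$k$.
\end{Thm}

\begin{Lem}
\label{height-lem}
For a Chow motive~$M$, the dimension of $F_v(M)$ depends only on the height of~$v$, and it is a non-decreasing function of the height.
\end{Lem}

\begin{proof}
We must study the rank of $Q_v$ on $H(M)\otimes L$, and we may assume that $L$ is perfect. Suppose first that $M$ is the motive of a smooth projective variety~$X$. Let $v$ have finite height~$h$, and choose $s_j\in L$ with $s_j^{p^h}=v_{h+j}/v_h$ for $j\geq1$. The operator $\theta=\sum_Is^IP^I$ on $H^*(X)\otimes L$ is unipotent, and (S\,2) gives
$$
\theta\circ(v_hQ_h)=Q_v\circ\theta\,.
$$
So the rank of $Q_v$ depends only on~$h$. The same holds for sums of Tate twists of such motives.

A general $M$ has a complement $M'$ such that $M\oplus M'$ is a sum of this kind. The points of height~$h$ form an irreducible subset of $\Spec(\Fp[v])$. At any of them, the ranks of $Q_v$ on $H(M)$ and on $H(M')$ are at most their values at the generic point of this subset. Their sum is constant, so both are constant. Finally, the closure of this subset contains all points of greater height, and we conclude by Proposition~\ref{F-prop}\,(c).
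\end{proof}

\begin{proof}[Proof of Theorem~\ref{type-thm}]
If the height of $v$ is large, then $Q_v$ acts by zero and $F_v(M)=H(M_{\bar k})\otimes L\neq0$. So the first statement follows from Lemma~\ref{height-lem}.

The unit has type~$0$. Let $n\geq1$ and $d=2p^{n-1}$. Let $X$ be a Godeaux--Serre variety of dimension~$d$ over~$\bar k$, that is, the quotient of a smooth complete intersection by a free linear action of~$\bbZ/p$. By the weak Lefschetz theorem, $H^q(B(\bbZ/p))\to H^q(X)$ is injective for $q\leq d$; see~\cite{ah}. If $x$ is the generator of degree one, it follows that $Q_{n-1}x=(Q_0x)^{p^{n-1}}$ is non-zero in~$H^d(X)$.

For $i\geq n$, the degree of $Q_i$ is at least $2d-1$. So $Q_i$ could be non-zero only on $H^0(X)$, or as a map from $H^1(X)$ to $H^{2d}(X)$. The first is excluded because $Q_i$ is a derivation, and the second by~\eqref{int-eq}. By Lemma~\ref{height-lem}, we thus have $\dim F_v(h(X))\geq\dim H^*(X)$ exactly when $v$ has height at least~$n$. Proposition~\ref{jump-prop} gives a Chow motive of type~$n$ over~$k$.
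\end{proof}

\begin{Rem}
The type should be compared with the $p$-level that Vishik~\cite{vis-tor} attaches to a Chow motive by means of algebraic cobordism. We do not know whether every $p$-level occurs.
\end{Rem}

\begin{Rem}
\label{final-rem}
The map $\varphi$ is not surjective. For instance, Ottem~\cite{ott} exhibits a non-zero idempotent correspondence with trivial integral cohomology class on a threefold. The motive it defines has non-empty support, and every $F_v$ annihilates it. Two further questions are left open. We do not know whether, for $k=\bbC$, the universality of Theorem~\ref{univ-thm} extends to all spectral spaces with a basis of cardinality~$2^{\aleph_0}$. Nor do we know whether that theorem holds for compact motivic spectra in place of motives.
\end{Rem}

\end{document}
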